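# Simplicial volume, canonical volume and Kodaira dimension in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Kähler $n$-fold satisfies $\|X\|\le(4\pi)^n\operatorname{vol}(K_X)$. If $K_X$ is pseudoeffective, the Gromov seminorm vanishes in all degrees above twice its numerical dimension. We also prove that the geometric Kodaira dimension is monotone under maps of non-zero degree in every dimension.

## 1. Introduction

Manifolds are connected. We write $\|\cdot\|_1$ for the Gromov seminorm and $\|M\|=\|[M]\|_1$ for the simplicial volume. For a compact complex $n$-fold $X$, put
$$\operatorname{vol}(K_X)=\limsup_{m\to\infty} n!\,h^0(X,mK_X)/m^n .$$
This number is positive exactly when the Kodaira dimension $\kappa(X)$ equals $n$.

### Known results

Neofytidis and Zhang [NZ] defined a geometric Kodaira dimension $\kappa^g$ and proved the following.

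* For closed geometric $5$-manifolds, $\kappa^g$ is monotone under maps of non-zero degree. It is maximal exactly when $\|M\|>0$.
* A compact Kähler threefold with $\|X\|>0$ has $\kappa=3$. A projective $n$-fold with $\|X\|>0$ has $\kappa\ne n-1,n-2,n-3$.

They reduced the general projective case to conjectures of Mumford and Kollár. A recent preprint [OA] announces Campana's abelianity conjecture. It supplies the statement about fundamental groups used in that reduction, and so offers a route to the qualitative implication $\|X\|>0\Rightarrow\kappa=n$. That route gives no bound on $\|X\|$.

Chen, Xiong and Zhang [CXZ] ask for the stronger inequality $\|X\|\le C_n\operatorname{vol}(K_X)$. The best result I know is due to Min, Zheng and Zhu [MZZ]. For Kähler surfaces, and for Kähler manifolds with **nef** canonical bundle, they prove it with
$$C_n=\frac{(2n)!}{n!}(2\pi)^n(2n-1)^n .$$

### New results

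Put $c_d=(2\pi)^d\binom{2d}{d}^{1/2}$, so that $c_d\le(4\pi)^d$.

**Theorem A.** *Let $X$ be a compact complex $n$-fold that is Kähler, or bimeromorphic to a compact Kähler manifold. Then*
$$\|X\|\le c_n\operatorname{vol}(K_X).$$
*In particular, $\|X\|>0$ implies $\kappa(X)=n$.*

This removes the nef hypothesis and replaces a superexponential constant by an exponential one. For surfaces the constant falls from $432\pi^2$ to $4\sqrt6\,\pi^2$.

If $K_X$ is pseudoeffective, let $\langle K_X^d\rangle$ denote its positive intersection products. Let $\nu=\max\{d:\langle K_X^d\rangle\neq0\}$ be its numerical dimension in the sense of [BDPP].

**Theorem B.** *Let $(X,\omega)$ be a compact Kähler $n$-fold with $K_X$ pseudoeffective.*

1. *For $1\le d\le n$, we have $\big\|[\omega]^{n-d}\cap[X]\big\|_1\le c_d\,\langle K_X^d\rangle\cdot[\omega]^{n-d}$.*
2. *The Gromov seminorm vanishes on $H_k(X;\mathbb R)$ for every $k>2\nu$.*

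The range in (2) is optimal, as the product of a torus with $\nu$ curves of genus two shows.

Now let $M=\Gamma\backslash\mathbb X$ be a closed geometric manifold. Thus $\mathbb X$ is a simply connected homogeneous Riemannian manifold, and $\Gamma$ is a discrete group of isometries acting freely. Let $Y$ be the symmetric space of the non-compact part of a Levi factor of $\operatorname{Isom}(\mathbb X)^\circ$. It may be a point. Set
$$\kappa^g(M)=\begin{cases}\tfrac12\dim Y&\text{if $\mathbb X$ is contractible,}\\-\infty&\text{otherwise.}\end{cases}\tag{1}$$
This reproduces the tables of [NZ] in dimensions at most five, and we take it as the precise definition in higher dimensions. Section 6 relates it to their fibration axiom.

**Theorem C.** *In every dimension $m\geq 1$, $\kappa^g$ extends to a homotopy invariant of all closed oriented $m$-manifolds that is monotone under maps of non-zero degree. A closed oriented geometric $m$-manifold has $\|M\|>0$ if and only if $\kappa^g(M)=m/2$.*

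The inequality for arbitrary non-Kähler complex manifolds is not settled here, and I do not claim that $c_n$ is optimal.

### Method and credit

We construct an incomplete Kähler metric with $\operatorname{Ric}\ge-1$ on a Zariski open subset of $X$. We prove a heat-flow gradient estimate on its cover and then apply Gromov's smoothing argument [Gr], in an $L^2$ form inspired by [BCG].

No novelty is claimed for Section 2. Regularity in big classes is the subject of Guyett–Mc Gowan [GM], and orthogonality on Kähler manifolds is a theorem of Tosatti [To]. I include proofs of the forms needed, so that nothing below depends on a recent preprint.

Section 4 is related to work of Honda, Székelyhidi and Guo–Song–Sturm on singular spaces; see [GSS], which also uses logarithms of gradients. The Kähler potentials there are bounded, whereas ours have poles.

## 2. Big classes

Let $(X,\omega)$ be a compact Kähler $n$-fold, and write $dd^c=i\partial\bar\partial$. Positive constants $c,C$ may change from line to line.

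Let $\theta$ be a smooth closed real $(1,1)$-form. A *good potential* for $\theta$ is a function $\psi\le-1$ with these properties:

* $\theta+dd^c\psi\ge c\omega$ as currents;
* locally $\psi=c_0\log\sum|f_i|^2+O(1)$, with $f_i$ holomorphic and $c_0>0$ a fixed constant;
* $\psi$ is smooth off its pole set.

We use the following standard facts.

**(F1)** [De] If $[\theta]$ is big, good potentials exist. If $\varphi$ is $\theta$-psh and $\varepsilon>0$, then $\theta+\varepsilon\omega$ has a good potential $\psi'\ge\varphi-C$.

**(F2)** [Bo], [BDPP, §3] The volume $\operatorname{vol}(a)$ is continuous on $H^{1,1}(X,\mathbb R)$ and positive exactly on the big cone, where it equals $\langle a^n\rangle$. It extends the volume of line bundles, is invariant under modifications, and does not decrease when a pseudoeffective class is added. For pseudoeffective $a$, we have $\langle a^d\rangle=\lim_{t\downarrow0}\langle(a+t[\omega])^d\rangle$.

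**(F3)** [Bo], [BDPP, §3] For big $a=[\theta]$, the volume is the supremum of $\int(\theta+dd^c\psi)^n$ over good potentials, the integral being taken off the poles. There are Kähler modifications $\mu_j$ with $\mu_j^*a=N_j+E_j$, where $N_j$ is nef and $E_j$ is effective, such that $\mu_{j*}(N_j^d)\to\langle a^d\rangle$ for all $d$.

**(F4)** [BEGZ, §§1, 4] Let $\beta$ be a positive current in a big class $a$, smooth on a Zariski open set $U$. Among such currents, the mass $\int_U\beta^n$ does not decrease when the potential becomes less singular. If this mass equals $\operatorname{vol}(a)$ and $\beta^n/\omega^n$ is bounded, then $\beta$ has minimal singularities. In that case $\beta^d$ has finite mass on $U$, and
$$\int_U\beta^d\wedge\xi=\langle a^d\rangle\cdot[\xi]$$
for every smooth closed form $\xi$ on $X$ of complementary degree.

**Proposition 2.1.** *Let $\psi$ be a good potential for $\theta$ with pole set $Z$, and put $U=X\setminus Z$. Let $B$ be a Kähler form with $\theta+B>0$. There are smooth functions $u_j\le C$ and $0\le\chi_j\le1$ on $X$ such that*
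$$G_j:=\theta+\chi_jB+dd^cu_j>0,\qquad G_j^n=e^{u_j}\omega^n,\tag{2}$$
*and $u_j\to\varphi$ in $C^\infty_{\rm loc}(U)$. The limit extends to a $\theta$-psh function with minimal singularities. On $U$, the form $\beta=\theta+dd^c\varphi$ satisfies*
$$\beta^n=e^\varphi\omega^n,\qquad \beta\ge c\,e^{C\psi}\omega .$$

*Proof.* **Approximate solutions.** A partition of unity gives a smooth function $\sigma\ge0$ with $\psi=c_0\log\sigma+O(1)$. Let $\chi_j=\chi(j\sigma)$, where $\chi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Uniformly in $j$,
$$D:=1+|\nabla\chi_j|^2+|\nabla^2\chi_j|\le C\sigma^{-2}\le Ce^{-N\psi}$$
for a constant $N$.

Let $v_j$ be a regularized maximum of $\psi$ and a very negative constant, chosen so that $v_j=\psi$ outside $\{j\sigma<1/2\}$. Then $\theta+\chi_jB+dd^cv_j$ is a smooth Hermitian metric. Cherrier's theorem [Ch] solves $(h+dd^cu)^n=e^{u+F}h^n$ for every Hermitian metric $h$ and every smooth $F$. This gives (2).

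At a maximum of $u_j$ we have $G_j\le\theta+B$, so $u_j\le C$. Let $\psi'$ be any good potential. At a minimum of $u_j-\psi'$ we have $G_j\ge c'\omega$. Hence
$$u_j\ge\psi'-C(\psi').\tag{3}$$

**Laplacian estimate.** We use Tsuji's barrier, together with a concave correction of the kind used by Phong and Sturm to absorb torsion. Drop the index $j$, and put
$$S=\operatorname{tr}_\omega G,\qquad \tau=\operatorname{tr}_G\omega,\qquad L=\operatorname{tr}_Gdd^c .$$
Fix $\delta>0$ with $\theta+(1+\delta)dd^c\psi\ge c\omega$. By (3), for a uniform constant $C_0$ the function $w=u-(1+\delta)\psi+C_0$ satisfies
$$w\ge1-\delta\psi,\qquad Lw\le n-c\tau,\qquad D\le Ce^{Nw/\delta}.$$

Take $\omega$-normal coordinates in which $G$ is diagonal, with eigenvalues $\lambda_i$. The form $G-\chi_jB$ is closed. Differentiating (2) twice and commuting derivatives therefore gives
$$LS\ge E-C(S+D)\tau,\qquad E=\sum_{i,l,k}\frac{|\partial_kG_{i\bar l}|^2}{\lambda_i\lambda_l}.$$
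For the same reason, $\partial_iS=\sum_k\partial_kG_{i\bar k}+T_i$ with $|T|_G^2\le CD\tau$. Cauchy–Schwarz gives $|\partial S-T|_G^2\le SE$. Thus
$$L\log S\ge-2|\partial\log S|_G\,|T|_G/S-C(1+D/S)\tau .$$

For $\Lambda>0$, the function $H=\log S-\Lambda w-\log w$ attains its maximum in $U$. At that point $\partial\log S=(\Lambda+1/w)\partial w$, so
$$2|\partial\log S|_G\frac{|T|_G}{S}\le\frac{|\partial w|_G^2}{w^2}+\frac{(\Lambda+1)^2w^2|T|_G^2}{S^2}.$$
The first term on the right is cancelled by the contribution of $-\log w$ to $LH$. We obtain
$$0\ge LH\ge\Big(c\Lambda-C_1-C_1\frac DS-C_1\frac{(\Lambda+1)^2w^2D}{S^2}\Big)\tau-(\Lambda+1)n,$$
with $C_1$ independent of $j$ and $\Lambda$. Fix $\Lambda\ge\max\{(3C_1+1)/c,\ N/\delta\}$. There are two cases at the maximum point.

* If $S\ge(\Lambda+1)wD$, then $\tau\le C$. Hence $S\le n\tau^{n-1}e^u\le C$, and $H\le C$.
* Otherwise, $H\le\log((\Lambda+1)D)-\Lambda w\le C$.

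Thus $S\le Ce^{-C\psi}$ on $U$. Together with (2) and (3), this gives $G_j\ge ce^{C\psi}\omega$.

**The limit.** On each compact subset of $U$, the function $\chi_j$ vanishes for large $j$. The complex Evans–Krylov estimate [Wa] and Schauder estimates give a subsequence converging in $C^\infty_{\rm loc}(U)$. Its limit $\varphi$ is bounded above, so it extends as a $\theta$-psh function. By (3), it is less singular than every good potential. So $\int_U\beta^n=\operatorname{vol}([\theta])$ by (F3) and (F4), and $\varphi$ has minimal singularities by (F4). ∎

**Corollary 2.2** (Tosatti [To]). *Every big class $a$ satisfies $\langle a^{n-1}\rangle\cdot a\le\operatorname{vol}(a)$.*

*Proof.* Let $A,B$ be Kähler forms with $[A-B]$ big, and apply Proposition 2.1 to $\theta=A-B$. The form $A_j=A+dd^cu_j=G_j+(1-\chi_j)B$ is Kähler. If $\lambda_i$ are its eigenvalues relative to $B$, then
$$A_j^n-nA_j^{n-1}\wedge B=\Big(1-\sum\lambda_i^{-1}\Big)A_j^n .$$
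Where this is positive, all $\lambda_i$ exceed $1$. There it is at most $\prod(1-\lambda_i^{-1})A_j^n=(A_j-B)^n\le G_j^n$. Integration and dominated convergence give
$$[A]^n-n[A]^{n-1}[B]\le\operatorname{vol}([A-B]).$$
By continuity, this also holds for nef classes with big difference.

Write $a=A-B$ with $A,B$ Kähler classes. On the modifications in (F3), apply the inequality to $N_j+t\mu_j^*A$ and $t\mu_j^*B$, where $t>0$. Their difference is big and has volume at most $\operatorname{vol}((1+t)a)$. Letting $j\to\infty$ gives
$$\operatorname{vol}(a)+nt\,\langle a^{n-1}\rangle\cdot a+O(t^2)\le(1+t)^n\operatorname{vol}(a).$$
Now let $t\downarrow0$. ∎

## 3. A metric with good cutoff functions

Put
$$\theta_t=-\operatorname{Ric}(\omega)+t\omega,\qquad a_t=[\theta_t]=2\pi c_1(K_X)+t[\omega],\qquad t_0=\inf\{t>0:a_t\text{ is big}\}.$$

**Proposition 3.1.** *For a dense set of $t>t_0$, there are a Zariski open set $U$, a Kähler form $\beta$ on $U$ with Riemannian metric $g$, and a smooth proper function $\rho:U\to[1,\infty)$ with the following properties.*

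1. *$\operatorname{Ric}(g)\ge-g$, and $\int_U\beta^d\wedge\omega^{n-d}=\langle a_t^d\rangle\cdot[\omega]^{n-d}$ for all $d$. In particular, $h=g+g_\omega$ has finite volume.*
2. *The $g$-ball of radius $ce^{-C\rho(x)}$ about $x$ is relatively compact in $U$, and $\rho\ge c\rho(x)$ on it.*
3. *There are $\zeta_\ell\in C_c^\infty(U,[0,1])$, equal to $1$ on $\{\rho\le\ell\}$, such that as $\ell\to\infty$,*
$$\int_U\big(|d\zeta_\ell|_g^2+\rho\,|\Delta_g\zeta_\ell|\big)dV_g\to0,\qquad\int_U|d\zeta_\ell|_h^2\,dV_h\to0 .$$
4. *$U$ carries a complete Kähler metric.*

*Proof.* Fix a non-empty open interval $I\subset(t_0,\infty)$. Consider the pole sets of all good potentials for all $\theta_t$ with $t\in I$. Closed analytic subsets of $X$ satisfy the descending chain condition, so one of these sets, $Z$, is minimal. Let it belong to $t$ and $\psi$. Take $U,\varphi,\beta$ from Proposition 2.1.

Choose $t'\in I$ with $t'>t$. By (F1), $\theta_{t'}$ has a good potential $\psi'\ge\varphi-C$. Its pole set lies in $Z$, so it equals $Z$ by minimality. The Nullstellensatz then gives $\psi'\le c\psi+C$. Hence
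$$\psi-C\le\varphi\le c\psi+C .$$
So $\rho=1+\sup\varphi-\varphi$ is proper on $U$ and comparable to $|\psi|$.

(1) The equation $\beta^n=e^\varphi\omega^n$ gives $\operatorname{Ric}(\beta)=-\beta+t\omega$. The integrals are given by (F4).

(2) The function $\sigma$ from the proof of Proposition 2.1 is Lipschitz. It therefore lies between $\sigma(x)/2$ and $2\sigma(x)$ on the closed $\omega$-ball of radius $c\sigma(x)$ about $x$. On that ball $\beta\ge c\sigma(x)^C\omega$. So a path from $x$ that leaves the ball has $g$-length at least $ce^{-C\rho(x)}$.

(3) The measure $\Delta_g\rho\,dV_g$ is a positive constant times $(\theta_t-\beta)\wedge\beta^{n-1}$. It has finite total variation by (1). Its integral is non-positive by (F4) and Corollary 2.2. Integration by parts gives
$$\frac1\ell\int_{\{\ell<\rho<2\ell\}}|d\rho|_g^2\,dV_g=\int_U\min\{1,(2-\rho/\ell)_+\}\,\Delta_g\rho\,dV_g.\tag{4}$$
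The right side tends to $\int_U\Delta_g\rho\,dV_g\le0$. So the left side tends to zero.

Put $\zeta_\ell=\chi(\rho/\ell)$. Its derivatives vanish outside $\{\ell<\rho<2\ell\}$, and on that set
$$|d\zeta_\ell|_g^2+\rho|\Delta_g\zeta_\ell|\le C\big(|\Delta_g\rho|+|d\rho|_g^2/\ell\big).$$
This proves the first limit.

The metric $h$ is Kähler, and $\Delta_h\rho=2\operatorname{tr}_{\beta+\omega}(\theta_t-\beta)$ is bounded. Identity (4) for $h$ therefore gives $\int|d\zeta_\ell|_h^2\,dV_h=O(1/\ell)$.

(4) For large $C$, the form
$$C\omega-dd^c\log\rho=C\omega+\frac{\beta-\theta_t}{\rho}+\frac{i\partial\rho\wedge\bar\partial\rho}{\rho^2}$$
is Kähler. It is complete because the proper function $\log\rho$ has bounded gradient for it. ∎

## 4. The heat flow on the cover

Fix data as in Proposition 3.1. Let $\Gamma=\pi_1(X)$, and let $\widetilde U$ be the preimage of $U$ in the universal cover $\widetilde X$. It is connected. Let $\Delta\le0$ be the Friedrichs Laplacian of $(\widetilde U,g)$, and put $R_\lambda=(\lambda-\Delta)^{-1}$ and $P_s=e^{s\Delta}$. The operators $\lambda R_\lambda$ and $P_s$ preserve positivity and contract $L^\infty$.

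**Proposition 4.1.** *For every bounded $f\in L^2(\widetilde U)$ and every $s>0$,*
$$(1-e^{-2s})\,|\nabla P_sf|^2\le P_s(f^2).$$

For complete metrics this follows from the reverse Poincaré inequality [BGL, §4.7]. Steps 1–5 deal with the incompleteness of $g$.

*Proof.* For a function $v\geq 0$ on $\widetilde U$, write $\Sigma v=\sum_{\gamma\in\Gamma}v\circ\gamma$, viewed as a function on $U$. Then $\int_U\Sigma v=\int_{\widetilde U}v$.

**Step 1: $C_c^\infty(\widetilde U)$ is dense in $W^{1,2}(\widetilde U)$.** Given $v\in W^{1,2}$, put $N=(\Sigma v^2)^{1/2}$. Then $|\nabla N|^2\le\Sigma|\nabla v|^2$. It follows that $v\min(1,k/N)\to v$ in $W^{1,2}$ as $k\to\infty$. We may therefore assume $N\le k$.

Now $\zeta_\ell v\to v$ in $W^{1,2}$, because
$$\int_{\widetilde U}v^2|\nabla\zeta_\ell|^2\le k^2\int_U|\nabla\zeta_\ell|^2\to0 .$$
Over $\operatorname{supp}\zeta_\ell$, the metric $g$ is comparable to $g_\omega$, which is complete on $\widetilde X$. Distance cutoffs for $g_\omega$ and mollification finish the step.

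In Steps 2–4, fix $\lambda>1$ and $f\in C_c^\infty(\widetilde U)$, and put $u=R_\lambda f$.

**Step 2: $dd^cu\in L^2$.** Let $\omega_c$ be a complete Kähler form on $U$. For $0<\varepsilon\le1$, let $u_\varepsilon=(\lambda-\Delta_\varepsilon)^{-1}f$, computed for the complete metric $\beta+\varepsilon\omega_c$ on $\widetilde U$. For these metrics, the $L^2$ norms of $u_\varepsilon$, $\nabla u_\varepsilon$ and $\Delta_\varepsilon u_\varepsilon$ are uniformly bounded.

On a Kähler manifold, integration by parts gives $\|dd^cv\|_2\le C\|\Delta v\|_2$ for $v\in C_c^\infty$, with a universal constant. On a complete manifold $C_c^\infty$ is a core for the Laplacian. So the norms $\|dd^cu_\varepsilon\|_2$ are uniformly bounded too.

By interior estimates, a subsequence converges locally smoothly as $\varepsilon\to0$ to a solution $u'$ of $(\lambda-\Delta)u'=f$. Fatou's lemma gives $u'\in W^{1,2}$ and $dd^cu'\in L^2$. By Step 1, $u'=u$.

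**Step 3: $Q:=\Sigma|\nabla u|^2$ satisfies $Q\le Ce^{C\rho}$.** Since $u\in L^2$, interior estimates show that the series converges in $C^\infty_{\rm loc}$.

Write $f=f_1-f_2$ with non-zero $f_i\ge0$ in $C_c^\infty$, and put $u_i=R_\lambda f_i>0$. Then $\Sigma u_i\le\lambda^{-1}\sup\Sigma f_i<\infty$. If $\rho(x)$ is large, then $\Delta u_i=\lambda u_i$ on the ball about $x$ given by Proposition 3.1(2), which is also relatively compact in $\widetilde U$.

The Cheng–Yau estimate [CY] says that a positive harmonic function $v$ on a relatively compact ball of radius $r\le1$ with $\operatorname{Ric}\ge-1$ has $|\nabla\log v|\le C/r$ at the centre. Apply it to $u_i(x)\cos(\sqrt\lambda\,z)$ on $\widetilde U\times\mathbb R$. This gives $|\nabla u_i|\le Ce^{C\rho}u_i$ where $\rho$ is large. Squaring and summing over $\Gamma$ proves the claim.

**Step 4: $\operatorname{Hess}u\in L^2$.** Split the Hessian endomorphism orthogonally as $H^++H^-$, where $H^+$ commutes with the complex structure $J$ and $H^-$ anticommutes with it. Put
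$$a^2=\Sigma|H^-|^2,\qquad b^2=\Sigma|H^+|^2,\qquad e=\Sigma\big(|\nabla u||\nabla f|\big).$$
Then $e\in L^1(U)$, and $b^2\in L^1(U)$ by Step 2. Bochner's formula gives
$$\tfrac12\Delta Q\ge a^2+b^2-e .$$
Since $|H^\pm Jv|=|H^\pm v|$, we have $|H^\pm v|^2\le\frac12|H^\pm|^2|v|^2$. Consequently
$$|\nabla Q|^2\le2Q(a+b)^2 .$$

For $k>0$, put $F=k\log(1+Q/k)$ and $y=k/(k+Q)$. Then
$$\begin{aligned}\tfrac12\Delta F&\ge y(a^2+b^2-e)-y(1-y)(a+b)^2\\&\ge y^2a^2-2yab-e\\&\ge\tfrac12y^2a^2-2b^2-e .\end{aligned}$$
By Step 3, $0\le F\le C_k\rho$. Hence, by Proposition 3.1(3),
$$\int_U\zeta_\ell\,\Delta F=\int_UF\,\Delta\zeta_\ell\to0 .$$
It follows that $\int_Uy^2a^2\le\int_U(4b^2+2e)$. Letting $k\to\infty$ gives $a\in L^2(U)$.

**Step 5: gradient commutation.** By Step 4, $|\nabla u|\in W^{1,2}$. The Bochner and Kato inequalities give, in the sense of distributions,
$$(\lambda-1-\Delta)|\nabla u|\le|\nabla f| .$$
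By Step 1 we may test against $(|\nabla u|-R_{\lambda-1}|\nabla f|)_+$. This shows that
$$|\nabla R_\lambda f|\le R_{\lambda-1}|\nabla f| .$$
By density, the inequality holds for all $f\in W^{1,2}$. Iterate it $k$ times with $\lambda=k/s$, multiply by $\lambda^k$, and let $k\to\infty$. The spectral theorem gives
$$|\nabla P_sf|\le e^sP_s|\nabla f|.\tag{5}$$

**Step 6: conclusion.** Let $f,\eta\in C_c^\infty$ with $\eta\ge0$. Their heat flows lie in $W^{1,2}\cap L^\infty$, so we may integrate by parts. By (5) and Jensen's inequality, for $0<r<s$,
$$\frac d{dr}\int(P_r\eta)(P_{s-r}f)^2=2\int(P_r\eta)\,|\nabla P_{s-r}f|^2\ge2e^{-2r}\int\eta\,|\nabla P_sf|^2 .$$
Integrating in $r$ proves the proposition for $f\in C_c^\infty$. The general case follows by approximation in $L^2$. ∎

An *equivariant partition* is a family $p=(p_\gamma)_{\gamma\in\Gamma}$ of smooth non-negative functions with $\sum p_\gamma=1$ and $p_{\gamma'\gamma}(\gamma'x)=p_\gamma(x)$. Its *Fisher metric* is the invariant quadratic form
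$$I_p=\sum_{p_\gamma>0}\frac{dp_\gamma^2}{p_\gamma}.$$

**Corollary 4.2.** *For every $\Lambda>1$, there is an equivariant partition $p$ on $\widetilde U$ with $I_p\le\Lambda^2g$.*

*Proof.* The cutoffs $\zeta_\ell$ show that $(U,g)$ is parabolic, and hence stochastically complete [Gri]. Brownian paths lift to coverings, so $P_s1=1$ on $\widetilde U$.

Let $\mathcal F$ be a measurable fundamental domain. It has finite volume. The functions $p_\gamma=P_s1_{\gamma\mathcal F}>0$ form an equivariant partition.

Fix $v\in T_x\widetilde U$ and a finite set $\Phi\subset\Gamma$. Put
$$f=\sum_{\gamma\in\Phi}\frac{dp_\gamma(v)}{p_\gamma(x)}\,1_{\gamma\mathcal F}.$$
Both $d(P_sf)(v)$ and $P_s(f^2)(x)$ equal $\sum_\Phi dp_\gamma(v)^2/p_\gamma(x)$. By Proposition 4.1, this sum is at most $(1-e^{-2s})^{-1}|v|_g^2$. Exhaust $\Gamma$ by finite sets and take $s$ large. ∎

## 5. Proofs of Theorems A and B

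Gromov's duality principle and mapping theorem [Gr] give, for $z\in H_k(X;\mathbb R)$,
$$\|z\|_1=\sup_b|\langle[b],z\rangle| .\tag{6}$$
Here $b$ runs over the invariant alternating cocycles $\Gamma^{k+1}\to[-1,1]$. Fix such a cocycle $b$, and a smooth closed $(2n-k)$-form $\xi$ on $X$.

For an equivariant partition $p$, define the invariant form
$$\Omega(p)=\sum b(\gamma_0,\dots,\gamma_k)\,p_{\gamma_0}\,dp_{\gamma_1}\wedge\dots\wedge dp_{\gamma_k}.$$
At a point $x$, choose $\gamma_1,\dots,\gamma_k$ independently with law $p(x)$. Cauchy–Schwarz and Cauchy–Binet give
$$|\Omega(p)(v_1,\dots,v_k)|\le\mathbb E\,\big|\det\big(d\log p_{\gamma_i}(v_j)\big)\big|\le\sqrt{k!\,\det\big(I_p(v_i,v_j)\big)}.\tag{7}$$

**Lemma 5.1.** *If $p$ is an equivariant partition on all of $\widetilde X$ with $I_p\le Cg_\omega$, then*
$$\int_X\Omega(p)\wedge\xi=\langle[b]\cup[\xi],[X]\rangle .$$

*Proof.* Suppose first that $p$ is locally finite. It then defines an equivariant map to the full simplex on $\Gamma$. The form $\Omega(p)$ is the pullback of the Whitney form of $b$, so it represents $[b]$.

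In general, choose $\eta_i\in C_c^\infty(\widetilde X,[0,1])$ with $|d\eta_i|\le1$, equal to $1$ on an exhausting sequence of compact sets. Put
$$N_i=\sum_\gamma(\eta_i\circ\gamma^{-1})\,p_\gamma,\qquad p^i_\gamma=(\eta_i\circ\gamma^{-1})\,p_\gamma/N_i .$$
By Dini's theorem, $N_i\to1$ uniformly. Also $\sum|dp_\gamma|\le(\operatorname{tr}I_p)^{1/2}\le C$. So $dN_i$ converges pointwise and boundedly to $\sum dp_\gamma$, which must vanish almost everywhere.

It follows that $\sum_\gamma\big(|p_\gamma^i-p_\gamma|+|dp_\gamma^i-dp_\gamma|\big)\to0$ boundedly and almost everywhere. The partitions $p^i$ are locally finite, so dominated convergence proves the lemma. ∎

**Lemma 5.2.** *The partition $p$ of Corollary 4.2 satisfies*
$$\int_U\Omega(p)\wedge\xi=\langle[b]\cup[\xi],[X]\rangle .$$

*Proof.* Fix a locally finite equivariant partition $q$ on $\widetilde X$ whose members are squares of smooth functions. Then $I_q\le Cg_\omega$. Define an equivariant partition on all of $\widetilde X$ by
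$$p^\ell=\sin^2(\pi\zeta_\ell/2)\,p+\cos^2(\pi\zeta_\ell/2)\,q .$$
It equals $p$ on $\{\rho<\ell\}$ and equals $q$ near $X\setminus U$. The inequality $(x+y)^2/(u+v)\le x^2/u+y^2/v$ gives, on $U$,
$$I_{p^\ell}\le Ch_\ell,\qquad h_\ell:=h+d\zeta_\ell^2,$$
with $C$ independent of $\ell$. In particular, Lemma 5.1 applies to each $p^\ell$.

The form $\xi$ is uniformly bounded for $h_\ell$, since $h_\ell\ge g_\omega$. By (7) and Proposition 3.1,
$$\int_{\{\rho\ge\ell\}}|\Omega(p^\ell)\wedge\xi|\le C\operatorname{Vol}_{h_\ell}\{\rho\ge\ell\}\le C\int_{\{\rho\ge\ell\}}\big(1+|d\zeta_\ell|_h^2\big)\,dV_h\to0 .$$
Finally, $|\Omega(p)\wedge\xi|\le C\,dV_h$ is integrable on $U$. Let $\ell\to\infty$. ∎

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\beta$ relative to $\omega$. Take $k=2d$ and $\xi=\omega^{n-d}$. In a unitary frame diagonalizing $\beta$, inequality (7) gives
$$|\Omega(p)\wedge\omega^{n-d}|\le\Lambda^{2d}\sqrt{(2d)!}\,(n-d)!\sum_{i_1<\dots<i_d}\lambda_{i_1}\cdots\lambda_{i_d}\,\frac{\omega^n}{n!}=\Lambda^{2d}\binom{2d}d^{1/2}\beta^d\wedge\omega^{n-d}.$$
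Apply Lemma 5.2, (6) and Proposition 3.1(1), and let $\Lambda\downarrow1$. For a dense set of $t>t_0$, we obtain
$$\big\|[\omega]^{n-d}\cap[X]\big\|_1\le\binom{2d}d^{1/2}\langle a_t^d\rangle\cdot[\omega]^{n-d}.\tag{8}$$

**Proof of Theorem A.** Suppose $X$ is Kähler. Take $d=n$ in (8) and let $t\downarrow t_0$. If $t_0=0$, then $\operatorname{vol}(a_t)\to(2\pi)^n\operatorname{vol}(K_X)$. If $t_0>0$, then $a_{t_0}$ is not big, so $\operatorname{vol}(a_t)\to0$. The inequality follows in both cases.

In general there is a modification $X'\to X$ with $X'$ Kähler. It has degree one and preserves plurigenera. Hence $\|X\|\le\|X'\|\le c_n\operatorname{vol}(K_X)$. ∎

**Proof of Theorem B.** Here $t_0=0$, so part (1) follows from (8) and (F2).

For part (2), put $d=\lfloor k/2\rfloor$ and $d'=\lceil k/2\rceil$, so that $d'>\nu$. Take $\Lambda=2$. The eigenvalues of $g$ relative to $g_\omega$ are the $\lambda_i$, each repeated twice. So (7) gives
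$$|\Omega(p)|_\omega\le C(n)\,(\lambda_1\cdots\lambda_d)^{1/2}(\lambda_1\cdots\lambda_{d'})^{1/2}.$$
By Lemma 5.2, (6) and Cauchy–Schwarz,
$$\big\|[\xi]\cap[X]\big\|_1\le C(n)\sup|\xi|_\omega\,\big(\langle a_t^d\rangle\cdot[\omega]^{n-d}\big)^{1/2}\big(\langle a_t^{d'}\rangle\cdot[\omega]^{n-d'}\big)^{1/2}.$$
As $t\downarrow0$, the first intersection number stays bounded and the second tends to zero. By Poincaré duality, every class in $H_k(X;\mathbb R)$ has the form $[\xi]\cap[X]$. ∎

## 6. Proof of Theorem C

Let $A(\Gamma)$ denote the largest amenable normal subgroup of a group $\Gamma$. The Lyndon–Hochschild–Serre spectral sequence
$$E^2_{p,q}=H_p\big(\Gamma/A(\Gamma);H_q(A(\Gamma);\mathbb Q)\big)\Longrightarrow H_{p+q}(\Gamma;\mathbb Q)$$
defines an increasing filtration $F_p$ of $H_*(\Gamma;\mathbb Q)$.

Let $M$ be a closed oriented $m$-manifold, and let $z_M\in H_m(\pi_1M;\mathbb Q)$ be the image of its fundamental class. Define
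$$\widehat\kappa(M)=\tfrac12\min\{p:z_M\in F_p\},$$
with $\widehat\kappa(M)=-\infty$ if $z_M=0$. This is a homotopy invariant.

**Monotonicity.** Let $f:M\to N$ have non-zero degree. Then $f_*\pi_1M$ has finite index in $\pi_1N$. Put $Q=\pi_1N/A(\pi_1N)$, so that $A(Q)=1$.

The image $H$ of $A(\pi_1M)$ in $Q$ is amenable. It is normalized by a finite-index normal subgroup $Q_0$ of $Q$. Hence
$$H\cap Q_0\subset A(Q_0)\subset A(Q)=1 .$$
So $H$ is finite, and its elements have finite conjugacy classes in $Q$. The elements with finite conjugacy class form an amenable normal subgroup, so $H=1$.

Thus $f_*$ maps $A(\pi_1M)$ into $A(\pi_1N)$, and therefore preserves the filtrations. Since $f_*z_M=(\deg f)\,z_N$, we conclude that $\widehat\kappa(M)\ge\widehat\kappa(N)$.

**Agreement with $\kappa^g$.** Let $M=\Gamma\backslash\mathbb X$ be geometric. The group $G=\operatorname{Isom}(\mathbb X)$ has finitely many components, and $\mathbb X=G/K$ with $K$ compact. Let $S$ be the largest centre-free semisimple quotient of $G^\circ$ without compact factors. Its symmetric space is $Y$. Put $r=\dim Y$.

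Conjugation gives a homomorphism $G\to\operatorname{Aut}(S)\subset\operatorname{Isom}(Y)$ with amenable kernel. Since $K$ fixes a point of $Y$, there is a $G$-equivariant fibre bundle
$$\mathbb F\to\mathbb X\to Y,\tag{9}$$
whose fibre is homotopy equivalent to $\mathbb X$.

A lattice in $G^\circ$ projects to a lattice in $S$. This is the Auslander–Wang theorem; see [Ra, Chapters V and VIII] and [Ge]. So the image $\overline\Gamma$ of $\Gamma$ is a lattice in $\operatorname{Aut}(S)$. By Borel density and the Tits alternative, $A(\overline\Gamma)=1$. Hence $A(\Gamma)$ is the kernel of $\Gamma\to\overline\Gamma$, and it acts freely and properly on $\mathbb F$.

Suppose $\mathbb X$ is contractible. The proper actions on the contractible manifolds $Y$ and $\mathbb F$ show that $E^2_{p,q}=0$ whenever $p>r$ or $q>m-r$. In total degree $m$, only the position $(r,m-r)$ remains. Since $M$ is aspherical, $z_M\ne0$. Therefore $\widehat\kappa(M)=r/2$.

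Suppose $\mathbb X$ is not contractible. Choose a maximal compact subgroup $K'\supset K$. Then $G/K'$ is a Euclidean space, and $K'/K\simeq\mathbb X$ is connected and is not a point. So $\dim G/K'<m$. Since $\Gamma$ acts properly on $G/K'$, we get $H_m(\Gamma;\mathbb Q)=0$ and $\widehat\kappa(M)=-\infty$.

Thus $\widehat\kappa=\kappa^g$ on geometric manifolds.

**Simplicial volume.** If $r<m$, then $\kappa^g(M)<m/2$ and $H_m(\overline\Gamma;\mathbb R)=0$. Quotients by amenable normal subgroups preserve the Gromov seminorm [Gr], so $\|M\|=0$.

If $r=m$, then $\mathbb F$ is a point. So $\kappa^g(M)=m/2$, and $M$ is a locally symmetric manifold of non-compact type. Then $\|M\|>0$ by Lafont–Schmidt [LS] and Bucher [Bu]. ∎

**Remark.** Axiom (A4) of [NZ] takes a supremum of sums $\kappa^g(F)+\kappa^g(B)$ over fibrations. Formula (1) is the sum attached to (9), and no bundle of geometric manifolds gives more. Indeed, the proof shows that in the aspherical case $A(\pi_1M)$ has rational homological dimension $\dim M-2\kappa^g(M)$. For a bundle $F\to M\to B$ of closed aspherical geometric manifolds, $A(\pi_1M)$ is an extension of a subgroup of $A(\pi_1B)$ by a subgroup of $A(\pi_1F)$. Hence $\kappa^g(M)\ge\kappa^g(F)+\kappa^g(B)$. If $F$ or $B$ is not aspherical, the sum is $-\infty$.
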